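\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newenvironment{claim}[1]{\par\medskip\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\pf}{\textit{Proof.} }
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\bR}{\mathbb R}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}\newcommand{\sZ}{\mathsf Z}
\begin{document}

\begin{center}\Large\bf
On the size of the locus of entire curves\\ in foliated projective varieties
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\textit{Abstract.} Demailly's generalization of the Green--Griffiths--Lang
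conjecture predicts that the entire curves tangent to a directed structure of
general type lie in a proper algebraic subvariety. We prove the corresponding
bound on Hausdorff dimension for all foliations, of any rank and with arbitrary
singularities, and inside every leaf. More precisely, if $\Lambda^pV^*$ is
strongly big, the entire curves in a leaf of $V$ cover, outside the base locus,
a set of Hausdorff dimension at most $2(p-1)$. The same holds relatively over a
base.

\textit{Keywords.} Entire curve, directed variety, foliation, jet differential,
holomorphic Morse inequalities, Hausdorff dimension, Sard theorem.

\textit{MSC classification 2020.} 32Q45, 32H30, 32S65.\par}

\section*{1. Introduction and goals}

Let $X$ be a complex projective manifold of dimension $n$, and let
$V\subset T_X$ be a saturated subsheaf. By an entire curve of $(X,V)$ we mean a
non constant holomorphic map $f:\bC\to X$ tangent to $V$. The conjecture of
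Green--Griffiths [GGr80] and Lang [Lan86] is the case $V=T_X$ of the following
one.

\begin{claim}{1.1. Conjecture \textnormal{([Dem21, 2.7])}}
If $(X,V)$ is of general type, its entire curves lie in a proper algebraic
subvariety of $X$.
\end{claim}

When $\Lambda^pV^*$ is strongly big, Demailly [Dem21, Theorem 7.4] shows that
entire curves lift to directed structures of rank at most $p-1$ in a jet bundle.
This does not say which points of $X$ lie on entire curves. Indeed the base locus
of jet differentials can project onto $X$ even if $X$ has no entire curve at all
[DR15]. For $V=T_X$ and $n=2$, Conjecture 1.1 has recently been proved by Guo,
Hou and Xie [GHX26a], after the work of McQuillan [McQ98]. Qin and Tian [QT26]
extended their method to manifolds with a suitably curved metric on
$\Lambda^2T_X$, assuming a reduction theorem for singularities of vector fields.
These results concern the case $p=2$, in which entire curves are leaves of
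foliations by curves.

Our goal is to turn Demailly's bound on the rank into a bound on the dimension of
the locus itself, for all $p$ and all integrable $V$. Let $\pi:X\to S$ be a
morphism to a projective variety, possibly a point, and let $U\subset X$ be a
dense Zariski open set on which $V$ is a subbundle.

\begin{claim}{1.2. Definition}
Let $1\le p\le\operatorname{rank}V$. We say that $\Lambda^pV^*$ is strongly big
on $U$ over $S$ if, for some $\pi$-ample line bundle $A$ and some $m\ge1$, the
bundle $S^m(\Lambda^pV^*)\otimes A^{-1}$ is generated on $U$ by finitely many
algebraic sections $\sigma$ which are bounded with respect to smooth metrics on
$T_X$ and~$A$.
\end{claim}

When $S$ is a point this is the hypothesis of [Dem21, Theorem 7.4].

\begin{claim}{1.3. Theorem}
Assume that $V$ is integrable and that $\Lambda^pV^*$ is strongly big on $U$
over $S$. Let $\mathrm{Ent}\subset X$ be the union of the entire curves of
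$(X,V)$ contained in fibers of $\pi$. Then for every leaf $L$ of $V_{|U}$,
\[ \dim_{\rm H}(\mathrm{Ent}\cap L)\le 2(p-1). \]
\end{claim}

There is no condition on the growth of the curves or on the singularities of
$V$, and $X$ need not be of general type. The bound is attained for $V=T_X$,
$p=n\ge2$, $U=X$ by Fermat hypersurfaces of large degree, which contain cones of
dimension $n-1$.

\begin{claim}{1.4. Corollary}
Let $V$ be a foliation of general type. There is a dense Zariski open set $U$
such that, in every leaf of $V_{|U}$, the entire curves cover a set of Hausdorff
codimension at least $2$. In particular, almost every point of $X$ lies on no
entire curve of $(X,V)$.
\end{claim}

Indeed, by the definition of general type [Dem21, 2.6] and Kodaira's lemma,
Theorem 1.3 applies with $p=\operatorname{rank}V$ on a modification of $X$. The
last assertion follows from Fubini's theorem, $\mathrm{Ent}$ being a Suslin set.

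For a family $X\to S$ and $V=T_X$, the condition in 1.2 is the kind of
positivity used by Ein [Ein88] and Voisin [Voi96] to study rational curves.
Theorem 1.3 makes it applicable to entire curves, for which no Hilbert scheme is
available. Here is the simplest example. Let
$\cX\subset\bP^n\times\bP^M$ be the universal hypersurface of degree $d$, with
$n+2\le d\le2n$. The bundle $T_\cX(1,0)$ is globally generated, and
\[ \Lambda^pT^*_\cX=\Lambda^{d-n-2}\big(T_\cX(1,0)\big)\otimes\cO(1,-M)
   \qquad\text{for }p=M+2n+1-d. \]
Hence the entire curves of almost every hypersurface of degree $d$ cover a set of
dimension at most $2(2n-d)$. For hyperbolicity itself, the optimal degree $2n-2$
is reached for almost every hypersurface of high dimension in [GHX26c], where
Hausdorff dimension is also the measure of size.

Theorem 1.3 falls short of Conjecture 1.1: it does not prove algebraic
degeneracy, and it does not exclude a single Zariski dense curve. For surfaces
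with $V=T_X$ it is weaker than [GHX26a].

The proof has two parts. In Sections 2--5 we show that an entire curve lifts to a
leaf of an algebraic foliation $\cG$ whose image in $V$ has non negative degree
and rank less than $p$. In Sections 6--8 we approximate the leaves of $\cG$ by
algebraic varieties of controlled degree. If $\mathrm{Ent}\cap L$ were too large,
a quantitative Sard lemma would move these varieties with small velocity in $p$
independent directions. The velocities are almost holomorphic along the curve,
and inserting them in $\sigma$ gives a contradiction.

\section*{2. The differential field of an entire curve}

Fix a countable algebraically closed field $\Bbbk\subset\bC$ over which the data
of 1.2 are defined. Let $f$ be an entire curve of $(X,V)$ in a fiber of $\pi$,
with $f(0)\in U$. Replacing $f(z)$ by $f(e^z-1)$ if necessary, we assume that $f$
is not a rational map. Let $X_f$ be the smallest $\Bbbk$-subvariety containing
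$f(\bC)$.

After replacing the $\sigma$ by products, we may assume that
$H=A\otimes\pi^*H_S$ is very ample, for some very ample $H_S$ on $S$. Let
$s_\beta$ be the affine coordinates given by $H_S$ on a chart containing the
point $\pi\circ f$. We regard the $\sigma$ as sections of
$S^m(\Lambda^pV^*)\otimes H^{-1}$, of norm $O(\max(1,|s_\beta|))$.

Let $\cK$ be the field of meromorphic functions generated over $\Bbbk$ by $z$, by
the affine coordinates $x_a$ of $f$ and by all their derivatives. Put
$\partial=d/dz$. A \emph{model} is a smooth projective $\Bbbk$-variety $Y$ with
$\Bbbk(X_f)\subset\Bbbk(Y)\subset\cK$, such that $Y\to X_f$ is a morphism. The
curve $f$ lifts to every model. We identify bundles and divisors with their
pull-backs to higher models.

For $\phi\in\cK$ put $\phi^\#=|\partial\phi|/\max(1,|\phi|^2)$. Then
\[ \log\max(1,\phi^\#)=\log\max(1,|\phi|^2,|\partial\phi|)-\log\max(1,|\phi|^2) \]
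is a Weil function of an effective divisor $\Delta_\phi$ on a suitable model. The
\emph{basic divisors} are the $\Delta_\phi$ and the polar divisors of $z$ and of
the $s_\beta$. The letter $\Delta$ will denote a finite sum of basic divisors.

Let $\cO$ be the valuation ring of a prime divisor not contained in
$\Delta_\phi$. If $\phi\in\cO$, then $\partial\phi\in\cO$. Applying this to
ratios of homogeneous coordinates and to their derivatives, we get:

\begin{claim}{2.1. Observation}
Given a model $Y$ and an integer $k$, there is a divisor $\Delta$ with the
following property. If $\cO$ is the valuation ring of a prime divisor outside
$\Delta$ on a sufficiently high model, then $\partial,\ldots,\partial^k$ map the
local ring of $Y$ at the center of $\cO$ into $\cO$.
\end{claim}

In particular the poles of $\partial^jx_a$ are bounded by $(j+1)H+\Delta$. By
clearing denominators, we see that for every line bundle $\mathcal L$ on a model,
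some class $CH+\Delta-\mathcal L$ is effective.

\begin{claim}{2.2. Definition}
A degree is a linear map
$\deg:\varinjlim_Y\operatorname{Pic}(Y)\otimes\mathbb Q\to\bR$ which is non
negative on effective classes, vanishes on basic divisors, and satisfies
$\deg H=1$.
\end{claim}

Degrees exist. One can take the limit of
$T_f(r,\mathcal L)/T_f(r,H)$ along an ultrafilter containing the complements of
the sets of finite measure, by the first main theorem and the lemma on the
logarithmic derivative. On each model a degree is a movable curve class
[BDPP13].

\begin{claim}{2.3. Lemma}
If $\deg\mathcal L\ge0$ for all degrees, then for every rational $\varepsilon>0$
some class $\mathcal L+\varepsilon H+\Delta$ is $\mathbb Q$-effective.
\end{claim}

\pf The function $\mathsf p(\mathcal M)=\inf\{t:\ tH+\Delta-\mathcal M
\text{ is $\mathbb Q$-effective for some }\Delta\}$ is finite and sublinear. By
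Hahn--Banach there is a linear form below $\mathsf p$ which agrees with
$\mathsf p$ at $-\mathcal L$. It is a degree, so $\mathsf p(-\mathcal L)\le0$.
\qed

Fix a degree. A \emph{normed space} is the $\cK$-vector space obtained from a
vector bundle on a model, together with that bundle. Subspaces and quotients
inherit norms, since they give subbundles and quotient bundles on higher models.
The degree of a normed space is that of its determinant. As usual
$\mu_{\max}$ is the supremum of the slopes of subspaces and $\mu_{\min}$ is the
infimum of the slopes of quotients; both are finite.

A $\cK$-linear map is \emph{bounded} if it is regular outside some $\Delta$ on
some model. This can be checked on the valuation rings of 2.1. A bounded
bijection does not decrease the degree, and a bounded surjection does not
decrease $\mu_{\min}$. The tensor product theorem for movable classes [GKP16],
applied on a model where a given quotient is defined, yields
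$\mu_{\min}(A_1\otimes A_2)\ge\mu_{\min}(A_1)+\mu_{\min}(A_2)$.

We write $T_Y$, $\Omega_Y$ for the normed spaces given by the tangent and
cotangent bundles of a model. Let $V_f=V\cap T_{X_f}$, viewed as a
$\cK$-subspace of $T_X$. \emph{In Sections 4--7 we assume that $\dim V_f\ge p$.}

\section*{3. A consequence of the holomorphic Morse inequalities}

The ring $\cD=\cK[\partial]$ acts on $\Omega=\Omega_{\cK/\Bbbk}$ by Lie
derivatives. Let $\cK_0\subset\cK$ be a finitely generated field containing $z$
and $\Bbbk(X_f)$, and put $\cK_{l+1}=\cK_l(\partial\cK_l)$. The transcendence
degree of $\cK_{l+1}/\cK_l$ is non increasing, hence equal to a constant
$w-1\le n$ for $l\ge l_0$. Let $Z$ be any model with function field
$\cK_{l_0+1}$. Such models dominate any given model.

Let $d=\dim Z$, and let $g$ be the lifting of $f$ to $Z$. It is tangent to the
subsheaf $W\subset T_Z$ of derivations whose restriction to $\cK_{l_0}$ is
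proportional to $\partial$. The rank of $W$ is $w$.

The jet $j_kg$ is a $\cK$-point of the jet space $J_kZ$. Let $\cJ_k$ be the
cotangent space of $J_kZ$ at this point, normed by means of a smooth
compactification. By 2.1, $j_kg$ is an $\cO$-point of $J_kZ$ outside some
$\Delta$. Hence $\cJ_k/\cJ_{k-1}\simeq\Omega_Z$, by an isomorphism bounded in
both directions, and $\deg\cJ_k=(k+1)\deg K_Z$. Let
$\Lambda_k=\sum_{j\le k}\cK\,\partial^j\Omega_Z\subset\Omega$ be the image of
$\cJ_k$, with the quotient norm. Its dimension is $d+k(w-1)$.

\begin{claim}{3.1. Proposition}
We have $\deg\Lambda_k\le o(k)$ as $k\to\infty$.
\end{claim}

Statements of a similar nature appear in [GHX26b, \S2], and first normal
coefficients of jet differentials are used in [QT26, \S4].

\pf Put $q=d-w$. Choose a rational frame $\omega_1,\ldots,\omega_d$ of $T^*_Z$
such that $\omega_1,\ldots,\omega_q$ span $W^\perp$ and $\omega_d=dz$. On jets of
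germs $\gamma(t)$ we use the fiber coordinates
\[ \xi_{ij}=(d/dt)^{j-1}\omega_i(\gamma'),\qquad 1\le i\le d,\quad1\le j\le k. \]
Call $\xi_{ij}$ normal if $i\le q$, and tangential otherwise. Generically $J_kW$
is defined by the vanishing of the normal variables. By counting dimensions,
$j_kg$ is the generic point of the slice $\xi_{d1}=1$,
$\xi_{d2}=\cdots=\xi_{dk}=0$ of $J_kW$. We order the variables first by $j$ and
then by $i$.

\textit{First step: the conormal space.} Let $\cN_k\subset\cJ_k$ be spanned by
the differentials of the normal variables. Their ordering defines a flag with one
dimensional quotients $N_{ij}$. By 2.1, $\partial$ induces bounded bijections
$N_{ij}\to N_{i,j+1}$. The symbol map $\cJ_j\to\Omega_Z$ sends $N_{ij}$ boundedly
onto $\langle\omega_1,\ldots,\omega_i\rangle/
\langle\omega_1,\ldots,\omega_{i-1}\rangle$. Thus $\deg N_{ij}$ increases to a
finite limit $\nu_i$ as $j\to\infty$. The kernel of $\cJ_k/\cN_k\to\Lambda_k$ has
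the bounded basis $d\xi_{d1},\ldots,d\xi_{dk}$, so its degree is non negative.
Therefore
\[ \deg\Lambda_k\le k\Big(\deg K_Z-\sum_{i\le q}\nu_i\Big)+o(k), \]
and we have to show that $\sum\nu_i\ge\deg K_Z$.

\textit{Second step: a section with a balanced leading monomial.} Let $A_Z$ be
ample on $Z$ and $\varepsilon>0$ rational. Put
\[ Q=\frac{M}{kd}\Big(1+\frac12+\cdots+\frac1k\Big),\qquad
   \mathcal L=Q(\varepsilon A_Z-K_Z). \]
We use Demailly's estimate [Dem11, \S2] in the non singular absolute case, with
the twist $\varepsilon A_Z-K_Z$. It gives $c_\varepsilon>0$ such that, for $k$
large and then $M$ large and divisible,
\begin{equation}\tag{3.2}
 h^0(Z,E^{\rm GG}_{k,M}T^*_Z\otimes\mathcal L)\ge
 c_\varepsilon\,Q^d\operatorname{rank}E^{\rm GG}_{k,M}T^*_Z .
\end{equation}
To define the leading monomial of a section, keep the monomials of smallest
degree in the normal variables. Among them take the lexicographically largest,
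comparing first the normal variables and then the tangential ones.

A triangular change of frame replaces $\xi_{ij}$ by a multiple of itself plus
other terms. If $\xi_{ij}$ is normal, each other term contains a smaller normal
variable. If it is tangential, each other term contains a normal variable or only
smaller tangential variables. So the leading monomial
$\xi^a=\prod\xi_{ij}^{a_{ij}}$ does not change. Outside codimension $2$, the flag
of the $\omega_i$ consists of subbundles, with quotients line bundles
$\mathcal L_i$ such that $\sum\mathcal L_i=K_Z$. The leading coefficient is
therefore a section of
\[ \mathcal L+\sum a_i\mathcal L_i=\varepsilon QA_Z+\sum(a_i-Q)\mathcal L_i,
   \qquad a_i=\sum\nolimits_ja_{ij}. \]
This line bundle has at most $C(\varepsilon Q+\sum|a_i-Q|)^d$ independent
sections.

As $M\to\infty$, the points $(ja_{ij}/M)$ equidistribute on the standard simplex.
Write a random point of the simplex as $(e_{ij}/\sum e_{ij})$, with independent
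exponential variables $e_{ij}$. Since $\sum1/j$ diverges and $\sum1/j^2$
converges, $a_i/Q\to1$ in $L^d$ as $k\to\infty$. Hence the leading monomials with
$\max|a_i-Q|>\varepsilon Q$ contribute less than the right hand side of (3.2).
There is thus a section $P$ whose leading monomial satisfies
$|a_i-Q|\le\varepsilon Q$ for all $i$.

\textit{Third step: evaluation.} Let $\nu$ be the normal degree of $\xi^a$. The
coefficient in $P$ of the normal part of $\xi^a$ is a non zero function on
$J_kW$. Reparametrizations of the slice are dense in $J_kW$, and they act on the
$\xi_{ij}$ by constant triangular matrices. After composing $P$ with a
reparametrization defined over $\Bbbk$, we may therefore assume that this
coefficient does not vanish at $j_kg$.

The function $P$ is regular on $J_kZ$ and vanishes to order $\nu$ at $j_kg$. Its
Taylor term of order $\nu$ is a bounded element of
$S^\nu\cN_k\otimes\mathcal L$. The leading coefficient of this term is a non zero
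bounded element of $\mathcal L\otimes\bigotimes_{i\le q,\,j}N_{ij}^{a_{ij}}$.
Hence $\deg\mathcal L+\sum_{i\le q}a_i\nu_i\ge0$. Divide by $Q$ and let
$\varepsilon\to0$.\qed

\section*{4. Directions of positive slope}

Proposition 3.1 only controls a determinant. To use it we must show that
directions of positive slope cannot persist on all models. For a model $Y$, let
$\Theta_Y\subset T_Y$ be the inverse image of $V_f$. Fix $t>0$, and let $P_Y$ be
the largest subspace of $\Theta_Y$ with $\mu_{\min}\ge t$. Then
$\mu_{\max}(\Theta_Y/P_Y)\le t$.

\begin{claim}{4.1. Proposition}
For some model $Y$, the image of $P_Y$ in $T_X$ is zero.
\end{claim}

We adapt the algebraicity argument of Bost [Bos01] and Bogomolov--McQuillan
[BM16]. We then use the theorem of Campana--P\u aun [CP19, Theorem 1.1]: a
foliation on a projective manifold whose minimal slope is positive with respect
to a movable class has algebraic, rationally connected leaves.

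\pf If $Y'$ dominates $Y$, then $P_{Y'}$ maps into $P_Y$. The images stabilize to
a subspace $\cP_Y$ with $\mu_{\min}(\cP_Y)\ge t$. The inverse limit $\cP$ is a
$\cK$-space of derivations of $\cK$, and it maps onto each $\cP_Y$. Assume that
its image in $T_X$ has dimension $\rho>0$.

\textit{First step: $\cP$ is stable by brackets.} Let $\theta,\theta'\in\cP$, and
let $\omega=\sum a_i\,dy_i\in\Omega_Y$ vanish on $P_Y$. Then
\[ \omega([\theta,\theta'])=\sum(\theta'a_i\;\theta y_i-\theta a_i\;\theta'y_i). \]
Take $Y'$ on which $P_Y$ is a subbundle. Since $V$ is integrable, the bracket
defines a bounded map $\cP_{Y'}\otimes\cP_{Y'}\to\Theta_Y/P_Y$. It vanishes
because $2t>t$. This holds for all $Y$, so $[\theta,\theta']\in\cP$.

\textit{Second step: algebraicity.} Choose $u_1,\ldots,u_\rho\in\Bbbk(X_f)$ and
$\theta_i\in\cP$ with $\theta_iu_j=\delta_{ij}$. Let $\cP'\subset\cP$ consist of
the derivations killing the $u_j$, or equivalently $\Bbbk(X_f)$. The brackets
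$[\theta_i,\theta_j]$ and $[\cP',\theta_i]$ lie in $\cP'$. Hence $\cP'$ kills all
iterated $\theta$-derivatives of the $x_a$, and the $\theta_i$ commute on them.
The series $x(\tau)=\sum\theta^\gamma x\;\tau^\gamma/\gamma!$ is a formal germ of
dimension $\rho$ in $X_f\otimes\cK$. Let $\Xi$ be its Zariski closure, and let
$R_l$ be the part of degree $l$ of the homogeneous coordinate ring of $\Xi$. As a
quotient of a trivial bundle, $R_l$ is a normed space of non negative degree.

Filter $R_l$ by the order of vanishing along $x(\tau)$. Choose models
$Y_1\leftarrow Y_2\leftarrow\cdots$ such that $\cP_{Y_i}$ is a subbundle on
$Y_{i+1}$. An element $\sum c_Ix^I$ of order $j$ gives the multilinear form
\[ (\eta_1,\ldots,\eta_j)\longmapsto\sum c_I\;\eta_j\cdots\eta_1(x^I) \]
on $\cP$, which depends only on the images of the $\eta_i$ in $T_X$. A local
section of $\cP_{Y_i}$ maps regular functions on $Y_i$ to regular functions on
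$Y_{i+1}$. So the $j$-th graded piece of $R_l$ injects boundedly into
$\cP_{Y_1}^*\otimes\cdots\otimes\cP_{Y_j}^*\otimes H^l$, and its slope is at most
$l-jt$. The mean value of $j$ is thus at most $l/t$, and the pieces with
$j\le2l/t$ make up at least half of $R_l$. It follows that
$\dim R_l=O(l^\rho)$, whence $\dim\Xi=\rho$.

Applying $\cP'$ and the $\theta_i$ to an identity $\sum c_Ix(\tau)^I=0$, we see
that the ideal of $\Xi$ is stable under the action of $\cP$ on coefficients. So
$\cP$ kills the field of definition $F_0$ of $\Xi$. The field
$F_1=F_0\cdot\Bbbk(X_f)$ has transcendence degree at most $\rho$ over $F_0$.
Hence $\cP$ restricts to the space of all $F_0$-derivations of $F_1$. On each
model $Y$ of $F_1$, $\cP_Y$ is therefore the tangent space to the fibers of one
and the same rational fibration. These fibers map generically finitely to $X$.

\textit{Third step: rational curves.} The norm of $\cP_Y$ is induced by $T_Y$,
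and its degree may exceed that of the corresponding saturated subsheaf of $T_Y$.
We show that the difference can be made small. By [AK00, Theorem 2.1], the
fibration has a toroidal model $Y_0\to(B,D_B)$ with $Y_0$ and $B$ smooth.
Given a toroidal model $Y_i\to B$, let $\mathcal N_i$ be the determinant of the
saturated conormal sheaf of the fibration. The vanishing ideal of
$\mathcal N_i\to\Lambda^{\dim B}T^*_{Y_i}$ is monomial. By blowing up strata we
get a toroidal model $Y_{i+1}$ on which this ideal is $\cO(-S_i)$. We have
\[ \mathcal N_i+S_i\le\mathcal N_{i+1}\le K_B+D_B, \]
the last inequality because $K_B+D_B$ is a subbundle of the bundle of logarithmic
forms. Hence $\deg S_i\to0$. The degree of the relative tangent sheaf on $Y_i$ is
$\deg\cP_{Y_i}-\deg S_i$, and the degree of a subsheaf is at most that of its
induced norm. So every non zero torsion free quotient of the relative tangent
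sheaf has degree at least $t-\deg S_i>0$, for $i$ large. By [CP19] the fibers are
rationally connected.

The bounded forms $ds_\beta$ vanish on $\cP_Y$. Thus $X_f$ is covered by a family
of rational curves $\psi:\bP^1\to X$ tangent to $V$ and contracted by $\pi$. At a
general point of a general member, every vector of $V\cap T_{X_f}$ is the value
of a variation field $\xi\in H^0(\psi^*T_X)$ of the family. Local first integrals
of $V$ are constant on each member, so $\xi$ stays in $V$ along $\psi$. As
$\dim V_f\ge p$, some $\sigma((\xi_1\wedge\cdots\wedge\xi_p)^m)$ is a non zero
bounded section of the negative line bundle $\psi^*A^{-1}$. This is absurd.\qed

\section*{5. The foliation attached to an entire curve}

Let $\Omega^0\subset\Omega$ be the $\cD$-module of forms vanishing on $\partial$,
and let $\cE$ be its torsion submodule. These are the autonomous elements of
control theory, cf.\ [Pom01]. The ring $\cD$ is a principal ideal domain and
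$\Omega$ is finitely generated. So $\cE$ has finite dimension over $\cK$, and
$\Omega^0/\cE$ is free.

The map $\omega\mapsto d\omega$ from $\cE$ to $\Lambda^2(\Omega/\cE)$ is
$\cD$-linear. It takes values in $\Lambda^2(\Omega^0/\cE)$, because
$i_\partial d\omega=\partial\omega\in\cE$. That module has no torsion, since
$\partial$ raises the total order on the tensor square of a free module. Hence
the map vanishes, and $\cE$ defines a foliation $\cG$ on every sufficiently high
model. The lifting of $f$ is tangent to $\cG$. As $V$ is integrable, its conormal
forms span a finite dimensional submodule of $\Omega^0$, and so they belong to
$\cE$. The image $G$ of $\cG$ in $T_X$ is thus contained in $V_f$. We give it the
induced norm. Its dual is the image of $\Omega_X$ in $\Omega/\cE$.

\begin{claim}{5.1. Proposition}
We have $\deg G\ge0$ for every degree, and $\dim G<p$.
\end{claim}

\pf If $\deg G<0$, then $G^*$ has a non zero subspace $A_1$ with
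$\mu=\mu_{\min}(A_1)>0$. Contraction with $\partial$ is bounded on $G^*$, so it
vanishes on $A_1$. Thus $A_1$ lies in the free module $\Omega^0/\cE$.

Take $t<\mu/n$ and $Y$ as in 4.1. The space $A_2=(\Theta_Y/P_Y)^*$ satisfies
$\mu_{\min}(A_2)\ge-t$, and its image in $\Omega/\cE$ contains $G^*$. Choose $Z$
as in Section 3, dominating $Y$ and such that $\cE\subset\Omega_Z$. We filter
$\Lambda_k/\cE$ by adding successively
\[ A_1,\ \partial A_1,\ldots,\partial^kA_1,\quad
   A_2,\ \partial A_2,\ldots,\partial^kA_2 . \]
At each step $\partial^j$ induces a bounded linear surjection from $A_1$ or $A_2$
onto the graded piece. The first $k+1$ pieces are non zero and have slope at
least $\mu$. The next ones have slope at least $-t$. The remaining quotient has
slope at least $\mu_{\min}(\Omega_Z)$. Its dimension is bounded independently of
$k$, because $\Omega_X$ and $dz$ generate $\Omega$ over $\cD$. Finally, the
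degree of $\cE\subset\Lambda_k$ does not decrease with $k$. We get
$\deg\Lambda_k\ge k(\mu-nt)-O(1)$, contradicting 3.1.

If $\dim G\ge p$, the $\sigma$ would be bounded generators of
$S^m(\Lambda^pG^*)\otimes H^{-1}$, and $\deg G$ would be negative.\qed

Put $c=p-\dim G\ge1$. By 2.3 there are an integer $e\ge1$ and a non zero rational
section $\mathbf t$ of $(\det G)^{2me}\otimes H^e$ with poles only along basic
divisors. Write $\mathbf t=\mathbf g^{2me}\otimes\mathbf t'$ locally, with
$\mathbf g\in\det G$. For each $\sigma$ and $w_1,\ldots,w_c\in V$, set
\begin{equation}\tag{5.2}
 \Psi(w_1,\ldots,w_c)=
 \sigma\big((\mathbf g\wedge w_1\wedge\cdots\wedge w_c)^m\big)^{2e}
 \otimes\mathbf t'\ \in H^{-e}.
\end{equation}
This depends only on the $w_a$ modulo $G$. There are finitely many non constant
$\phi_i\in\cK$ such that, on a dense Zariski open set of a model,
\begin{equation}\tag{5.3}
 |\Psi(w_1,\ldots,w_c)|\le C\max(1,|z|,|s_\beta|,\phi_i^\#,|w_a|)^C .
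\end{equation}
From now on we embed $X$ by $H^e$, and the $x_a$ are the affine coordinates of
this embedding. Then $\Psi$ is a vector of the affine cone over $X$, lying on the
line of the base point.

\section*{6. Algebraic approximation of leaves and a Sard lemma}

A \emph{foliated chart} is a smooth closed subvariety of an affine space,
together with a foliation and regular functions
$u_1,\ldots,u_s,y_1,\ldots,y_q$. We require that their differentials form a
frame, and that the foliation be spanned by regular commuting fields
$\nabla_i=\partial/\partial u_i+\sum a_{ij}\,\partial/\partial y_j$. We put
$\omega_j=dy_j-\sum a_{ij}du_i$. A \emph{small plaque} centered at $o$ is a set
$\{e^{\tau\nabla}o:\ |\tau|<\varepsilon\}$, where the flow is defined near the
closed polydisc $|\tau|\le4\varepsilon$.

Choose over $\Bbbk$ a foliated chart $X^0\subset U$ for $V$ containing $f(0)$,
and a foliated chart
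\[ Z^0=\operatorname{Spec}\Bbbk[z,\ \partial^jx_a\ (j\le l),\ 1/G_0] \]
for $\cG$, with a morphism $\varpi:Z^0\to X^0$. Here $l$ is large and $G_0$ is a
non zero differential polynomial. We arrange that the $s_\beta$, $\phi_i$,
$\partial\phi_i$ and $\Psi$ are regular on $Z^0$, and that (5.3) holds there. We
also arrange that $T_{Z^0}\to\varpi^*(T_X/V)$ has constant rank. By means of a
regular projection onto its kernel, we extend $\Psi$ to arbitrary vectors of
$T_{Z^0}$. It becomes a polynomial in the $\omega_j(w_a)$ with regular
coefficients. We also fix a point $o\in X^0$.

As $f$ varies, only countably many triples of charts and maps $(Z^0,X^0,\varpi)$
occur. This section depends only on such a triple and on $o$. For a large integer
$E$, put $\ell=\max(n,\dim Z^0)$ and
\[ \kappa=E^5,\quad\lambda=E^6,\quad D=E^{12\ell},\quad\Gamma=D\lambda,\quad
   \eta=e^{-5D\lambda},\quad K=\exp\big((\log E)^{3/2}\big). \]
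In either chart, let $P(u,y_j)$ be a polynomial of degree at most $D$ in $s+1$
variables, whose coefficient vector has norm $1$. Define regular functions
$c_{\gamma,k}$ by
\begin{equation}\tag{6.1}
 P\big(u(x)+\tau,\ y_j(e^{\tau\nabla}x)+\zeta\big)
 =\sum c_{\gamma,k}(x)\,\tau^\gamma\zeta^k .
\end{equation}
For $|\gamma|\le\Gamma$ they are given by polynomials of degree $O(\Gamma)$, with
coefficients of size $\exp O(\Gamma\log\Gamma)$.

Since $D$ is much larger than $E^{11s}$, for every point $b$ there is such a $P$
vanishing to order $DE^{11}$ at $b$ along the leaf. We call it an
\emph{approximant} at $b$. On a given small plaque centered at $b$, the Schwarz
lemma and Cauchy's inequalities give, for $E$ large,
\begin{equation}\tag{6.2}
 |c_{\gamma,0}|\le\exp(-DE^{11}/2),\qquad|\gamma|\le\Gamma .
\end{equation}
The hypersurface $P=0$ may be very singular. The next lemma replaces $P$, near
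each point, by a derivative whose differential is almost proportional to
$\omega_j$.

\begin{claim}{6.3. Lemma}
Assume that $|x|\le\exp(E^4)$ and that $|c_{\gamma,0}(x)|\le\eta$ for all
$|\gamma|\le\Gamma$. Then there are a function $Q=c_{\gamma,k}$ with
$|\gamma|\le\Gamma$, and a number $a$ with $|a|\ge e^{-4D\lambda}$, such that
\[ |Q|+\sum_i|\nabla_iQ|\le e^{-2\lambda/3}|a|,\qquad
   |\partial Q/\partial y_{j'}-a\,\delta_{jj'}|\le e^{-\kappa/3}|a|
   \quad(1\le j'\le q) \]
at all points $e^{\tau\nabla}x$ with $|\tau|\le e^{-2\kappa}$.
\end{claim}

\pf Let $\mathsf M$ be the largest of the weighted coefficients
$|c_{\gamma,k}(x)|e^{-\kappa|\gamma|-\lambda k}$. The flow at $x$ is defined for
$|\tau|\le\exp(-CE^4)$. As $(\tau,\zeta)$ runs over $|\tau|\le e^{-\kappa}/2$,
$|\zeta|\le e^{-\lambda}/2$, the argument of $P$ in (6.1) covers a polydisc of
radius $e^{-2\lambda}$. On it $\sup|P|\ge e^{-3D\lambda}$, so
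$\mathsf M\ge e^{-4D\lambda}$.

Cauchy's inequalities give $|c_{\gamma,k}(x)|\le\exp(CE^4(D+|\gamma|))$. Hence
the maximum is not attained for $|\gamma|\ge\Gamma$. By hypothesis it is not
attained for $k=0$ either. Suppose that it is attained at $(\gamma,k+1)$, and put
$Q=c_{\gamma,k}$, $a=(k+1)c_{\gamma,k+1}(x)$.

Moving $x$ along the leaf translates $\tau$ in (6.1). For a translation of size
at most $e^{-2\kappa}$, the weighted coefficients with $|\gamma|\le\Gamma$ change
by at most $e^{-\kappa/2}\mathsf M$. Since
$\nabla_iQ=(\gamma_i+1)c_{\gamma+e_i,k}$, the first estimate follows. For the
second one, write
$\partial y_j(e^{\tau\nabla}x)/\partial y_{j'}=\sum J_\beta\tau^\beta$. Then
$J_0=\delta_{jj'}$, $|J_\beta|\le\exp(CE^4|\beta|)$, and
\[ \partial Q/\partial y_{j'}=(k+1)\sum\nolimits_\beta J_\beta\,
   c_{\gamma-\beta,k+1}. \]
By maximality, $(k+1)|c_{\gamma-\beta,k+1}|\le2e^{-\kappa|\beta|}|a|$. So the
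terms with $\beta\ne0$ are negligible.\qed

On $X^0$ we fix approximants at $o$, one for each $y_j$. On $Z^0$ we let them
vary with $b$. They span the kernel of a matrix $M(b)$ with regular entries.
Divide the characteristic polynomial of $M^*M$ by the largest possible power of
the variable, and evaluate the result at $M^*M$. This gives a non zero multiple
of the projection onto the kernel. So there are $E^{O(1)}$ formulas, polynomial
of degree $E^{O(1)}$ in $(b,\bar b)$, such that at each $b$ one of them gives,
after normalization, a full set of approximants $P_{j,b}$. We call these formulas
\emph{types}. Each type is used on the open set where none of its polynomials is
zero.

Fix a type, and consider the parameters $(b,x_0)\in Z^0\times X^0$. Let $\cQ$ be
the following family of functions of $(b,x_0,x)$, where $x\in Z^0$:

(a) the coefficients of the $P_{j,b}$, and their functions $c_{\gamma,k}(x)$ with
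$|\gamma|\le\Gamma$;

(b) the functions $c_{\gamma,k}(\varpi x)$ of the approximants at $o$, with
$|\gamma|\le\Gamma$;

(c) the affine coordinates of $\varpi x-x_0$.

Let $\|\cdot\|$ be the metric on $Z^0$ induced by the Fubini--Study metrics of
its ambient space and of $X$.

\begin{claim}{6.4. Definition}
A real tangent vector $v$ at $(b,x_0)$ is admissible if, for every $x\in Z^0$
with $|x|\le\exp(E^4)$, there is $w\in T_{Z^0,x}$ such that
\[ \|w\|\le K,\qquad|dQ(v,w)|\le K(|Q|+\eta)\quad\text{for all }Q\in\cQ . \]
We call $w$ a velocity of $v$ at $x$.
\end{claim}

Let $v^X$ be the $x_0$-component of $v$. If $|x_0|\le E$ and $v$ is admissible,
then $|v^X|\le K^2$; use (c) at a fixed point $x$. Let $\Sigma_E$ be the set of
$x_0\in X^0$ with $|x_0|\le E$ such that, for some type and some $b$, there do
\emph{not} exist admissible vectors $v_1,\ldots,v_p$ at $(b,x_0)$ whose complex
exterior product satisfies
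\begin{equation}\tag{6.5}
 |v_1^X\wedge\cdots\wedge v_p^X|\ge K^{-4p^2}.
\end{equation}

\begin{claim}{6.6. Proposition}
The set $\Sigma=\limsup_{E\to\infty}\Sigma_E$ has Hausdorff dimension at most
$2p-2$.
\end{claim}

\pf The argument is in the spirit of Yomdin's quantitative Sard theorem [YC04].
Call a semialgebraic set \emph{tame} if it lies in a space of fixed dimension and
is described by $E^{O(1)}$ polynomials of degree $E^{O(1)}$. We use the following
consequences of cylindrical decomposition [BPR06]. Tame sets are stable under a
bounded number of quantifiers, and tame families of non empty sets have tame
sections. A tame function of one variable is $C^1$ and monotone on each of
$E^{O(1)}$ intervals. The sets $\Sigma_E$ and the relation of admissibility are
tame.

Consider a tame arc $t\mapsto(b(t),x_0(t))$ for a fixed type, with $|x_0|\le E$.
Let $I$ be the set of times at which its derivative is not admissible. For
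$t\in I$, choose tamely a point $x(t)$ at which no velocity exists. The functions
of $\cQ$ are bounded by $\exp(E^{O(1)})$ at these points. Piecewise monotonicity
gives
\[ \int_I\Big(\|x'(t)\|+\sum_{Q\in\cQ}\frac{|dQ/dt|}{|Q|+\eta}\Big)dt
   \le E^{O(1)}. \]
The integrand exceeds $K$, since $x'(t)$ is not a velocity. Hence
$|I|\le E^{O(1)}/K$.

Let $\operatorname{pr}$ be an orthogonal projection of the ambient space of $X^0$
onto $\bR^{2p-1}$. We claim that for $E$ large, $\operatorname{pr}(\Sigma_E)$
contains no cube of side $K^{-1/2}$. Otherwise we choose tamely, over such a
cube, a point $x_0\in\Sigma_E$ with a corresponding type and point $b$. By the
above estimate and Fubini's theorem, there is a point where all $2p-1$ partial
derivatives $v_i$ of this section are admissible. The $v_i^X$ project to an
orthonormal basis, so their real exterior product has norm at least $1$. If (6.5)
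failed for all $p$-tuples, they would lie within $CK^{-4p}$ of a complex subspace
of dimension $p-1$. Their real exterior product would then be
$O(K^{2(2p-2)-4p})$, a contradiction.

Thus, in a grid of side $K^{-1/2}$, every cube meeting
$\operatorname{pr}(\Sigma_E)$ meets its boundary. The boundary lies in a
hypersurface of degree $E^{O(1)}$, so there are at most $E^{O(1)}K^{p-1}$ such
cubes [YC04]. The series $\sum E^{O(1)}K^{-\varepsilon}$ converges for every
$\varepsilon>0$. Therefore $\dim_{\rm H}\operatorname{pr}(\Sigma)\le2p-2$. Since
$\Sigma$ is a Borel set, the projection theorem of Marstrand and Mattila [Mat95,
Chapter 9] gives the same bound for $\Sigma$.\qed

\section*{7. Discs of minimal size}

Most of the area of $f$ on a large disc may sit in extremely small bubbles, on
which the approximants are not small. We therefore replace $f$ by the most
economical map that imitates it. Let $F=(F_a)$ be an entire lifting of $f$ to
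homogeneous coordinates, with $x_a=F_a/F_0$. Let $R$ be large.

\begin{claim}{7.1. Definition}
A disc of size $N$ is a holomorphic vector valued function $h$ on
$\{|z|<\rho_N\}$, where $\rho_N=R(2-1/N)$, such that
\[ |h|\le e^N,\qquad\sup_{|z|\le1}|h|\ge1,\qquad
   \sup_{|z|\le1}|h\wedge F|\le\exp\big(-e^{\sqrt N}\big). \]
\end{claim}

A multiple of $F$ is such a disc for $N$ large. Let $N=N(R)$ be the smallest
integer $N\ge\log R$ for which a disc of size $N$ exists, and let $h$ be one.

We have $\log R=o(N)$ as $R\to\infty$. Otherwise $N\le C\log R$ along a sequence.
By Cauchy's inequalities, a subsequence of $h/\sup_{|z|\le1}|h|$ would converge
to a non zero polynomial vector proportional to $F$, and $f$ would be rational.

Fix a small $\delta>0$ and put
\[ E=\big\lceil\exp\sqrt{\delta N}\,\big\rceil,\qquad\rho^{(i)}=\rho_N-iR/N . \]
Note that $K=e^{o(N)}$, and that $N^C\le E^\varepsilon$ for all $C$ and
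$\varepsilon>0$ when $R$ is large. We call a quantity \emph{tiny} if it is
$O(\exp(-E^{C_0}))$, where $C_0$ can be made as large as we wish by decreasing
$\delta$. A tiny quantity remains tiny after multiplication by $\exp(E^{O(1)})$.
By the three circles theorem, $h\wedge F$ is tiny on $\{|z|\le3\}$.

For a rational expression $P$ in $z$ and the $\partial^jx_a$, let $P[h]$ be its
value for $x_a=h_a/h_0$. Let $g$ and $g_h$ be the maps obtained by evaluating the
coordinates of $Z^0$ on $F$ and on $h$. Assume that $f(0)$ lies in a small plaque
centered at $o$. Fix a small closed disc $\mathbb D_0\subset\{|z|<1\}$, of center
$z_0$, with the following properties:

-- $F_0$, $G_0[F]$, and the numerators and denominators of the $\phi_i[F]$ and
$\phi_i[F]-1$ do not vanish on $\mathbb D_0$;

-- $f(\mathbb D_0)$ lies in the plaque centered at $o$, and $g(\mathbb D_0)$ lies
in a small plaque centered at $b=g(z_0)$.

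Let $P$ be a differential polynomial of bounded order, of degree at most
$\mathsf d=E^{O(1)}$, with complex coefficients bounded by $e^{\mathsf d}$. Then
$h_0^{C\mathsf d}P[h]$ is holomorphic and $O(e^{C'\mathsf dN})$ on
$\{|z|<\rho^{(1)}\}$, and $(h_0F_0)^{C\mathsf d}(P[h]-P[F])$ is tiny on
$\{|z|\le2\}$. The harmonic measure of $\mathbb D_0$ in $\{|z|<\rho^{(1)}\}$ is
at least $1/C'N^2$ on $\{|z|\le\rho^{(2)}\}$. So for $T\le E^{C_0}$,
\begin{equation}\tag{7.2}
 \sup_{\mathbb D_0}|P[F]|\le e^{-T}\ \Longrightarrow\
 \sup_{|z|\le\rho^{(2)}}\big|h_0^{C\mathsf d}P[h]\big|
 \le\exp\big(C'\mathsf dN-T/C'N^2\big).
\end{equation}

Next consider $h_0$, $G_0[h]$, and the numerators and denominators of the
$\phi_i[h]$ and $\phi_i[h]-1$. After multiplication by powers of $h_0$, these are
finitely many holomorphic functions $\psi$ with $|\psi|\le e^{CN}$. They satisfy
$\sup_{\mathbb D_0}|\psi|\ge e^{-CN}$, because
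$\sup_{\mathbb D_0}|h|\ge e^{-CN}$ by the two constants theorem. Let $\sZ$ be the
set of their zeros in $\{|z|\le\rho^{(2)}\}$, and put
$d(z)=\min(1,\operatorname{dist}(z,\sZ))$. The Poisson--Jensen formula gives
\begin{equation}\tag{7.3}
 \sum_{a\in\sZ}\log\frac{\rho^{(1)}}{\max(1,|a|)}\le CN,\qquad\#\sZ\le CN^2,
\end{equation}
and, for $|z|\le\rho^{(3)}$,
\begin{equation}\tag{7.4}
 \log|\psi(z)|\ge-N^C\log\frac2{d(z)},\qquad
 \phi_i[h]^\#(z)\le\Big|\frac{\phi_i[h]'}{\phi_i[h]}(z)\Big|\le\frac{N^C}{d(z)}.
\end{equation}

\begin{claim}{7.5. Lemma}
There are a number $\vartheta\in[E^2,E^3]$ and a holomorphic function $B$ on
$\{|z|<\rho^{(1)}\}$, with $|B|\le1$ everywhere and $|B|\ge e^{-o(N)}$ on
$\{|z|\le1/2\}$, such that
\[ |B(z)|\,\phi_i[h]^\#(z)\le e^{3\vartheta}\qquad
   \text{if }|z|\le\rho^{(3)}\text{ and }d(z)\ge r_0:=e^{-N\vartheta}. \]
\end{claim}

\pf Put $t_j=E^2N^{2j}$. Choose an increasing sequence of maximal
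$e^{-t_j}$-separated subsets $\sZ_j\subset\sZ$. The number of $j$ with
$t_j\le E^3$ tends to infinity. So for one of them, $\sZ_{j+1}\setminus\sZ_j$
contributes $o(N)$ to the sum in (7.3). Let $\vartheta=t_j$, and let $B$ be the
Blaschke product of the points $a\in\sZ_{j+1}\setminus\sZ_j$ with $|a|\ge1$. The
lower bound for $B$ follows from Harnack's inequality.

Write $\phi=\phi_i[h]$. If $|z|\le2$, then $\phi^\#$ differs from the bounded
function $\phi_i[F]^\#$ by a tiny amount. If $d(z)\ge e^{-2\vartheta}$, we use
(7.4). Otherwise, let $a$ be a point of $\sZ_{j+1}$ nearest to $z$, so that
$|z-a|\le2d(z)$, and put
\[ d'=\min\big(e^{-2\vartheta},\
   \operatorname{dist}(z,\sZ_{j+1}\setminus\{a\})\big). \]
We claim that $\phi^\#(z)\le N^C/d'$. This follows from (7.4) if $d'\le Nd(z)$.
If $d'>Nd(z)$, then $\phi$ omits $0,1,\infty$ on the annulus
$2e^{-N^2\vartheta}<|\zeta-a|<d'/4$. Away from two collars of bounded modulus,
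the image of this annulus has small spherical diameter. Indeed its circles are
short for the hyperbolic metric, so either they are mapped into one cusp of
$\bC\setminus\{0,1\}$, or $\phi$ lifts to a bounded holomorphic function. Thus
$\phi$ or $1/\phi$ is bounded by $2$ there, and Cauchy's formula gives
\[ \phi^\#(z)\le C\big(1/d'+e^{-N^2\vartheta}/r_0^2\big)\le2C/d'. \]
This proves the claim, and the lemma if $d'=e^{-2\vartheta}$. If
$d'<e^{-2\vartheta}$, two points of $\sZ_{j+1}$ lie within $d'$ of $z$. They
cannot both belong to $\sZ_j$, so $|B(z)|\le CNd'$.\qed

Let $\mathcal U=\{z:\ |z|\le\rho^{(4)},\ d(z)\ge2r_0\}$.

\begin{claim}{7.6. Lemma}
On the disc of radius $e^{-3\kappa}$ about any point of $\mathcal U$, the map
$g_h$ differs by a tiny amount from a holomorphic curve
$z\mapsto e^{\tau(z)\nabla}x$ with $x\in Z^0$ and $|\tau(z)|\le e^{-2\kappa}$.
The hypotheses of 6.3 hold at $x$ for all approximants at $b$, and at $\varpi x$
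for the approximants at $o$.
\end{claim}

\pf By (7.4), $g_h$ and $g_h'$ are bounded by $\exp(E^{7/2})$ on this disc, and
so are the inverses of all the functions $\psi$. The curve $g$ satisfies the
equations of $Z^0$ and the tangency equations $g'=\sum u_i(g)'\,\nabla_i(g)$. By
(7.2), $g_h$ satisfies them up to tiny errors. The \L ojasiewicz inequality
provides a point $x\in Z^0$ at a tiny distance from the value of $g_h$ at the
center. Gronwall's lemma in the flow box of $x$ then gives the first assertion.

For the second one, clear the powers of $G_0$ and apply (7.2) to (6.2), with
$\mathsf d=\Gamma N$. For $|\gamma|\le\Gamma$ we get
$|c_{\gamma,0}(g_h)|\le\exp(\Gamma E^4-DE^{11}/CN^2)\le\eta^2$. The same argument
applies to $c_{\gamma,0}\circ\varpi$.\qed

\section*{8. Proof of Theorem 1.3}

\begin{claim}{8.1. Proposition}
If $\dim V_f\ge p$ and $f(0)$ lies in a small plaque centered at $o$, then
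$f(0)\in\Sigma$.
\end{claim}

\pf Assume that $x_0=f(0)$ is not in $\Sigma$. Take $\delta$ small and $R$ large,
so that $x_0\notin\Sigma_E$. Choose a type giving approximants at $b=g(z_0)$.
There are admissible vectors $v_1,\ldots,v_p$ at $(b,x_0)$ satisfying (6.5). We
shall construct a disc of size $\lfloor\delta N\rfloor$.

\textit{First step: the velocities are almost holomorphic.} Cover $\mathcal U$ by
discs $\mathbb D_\nu$ as in 7.6, with a partition of unity $\chi_\nu$ such that
$\sum|d\chi_\nu|\le Ce^{3\kappa}$. Let $x_\nu(z)$ be the corresponding curves in
$Z^0$. Lemma 6.3, applied to the approximants at $b$, gives functions
$Q_1,\ldots,Q_q$ and numbers $a_1,\ldots,a_q$. Let $\dot Q_j$ be the derivative
of $Q_j$ with respect to the parameters along $v_i$. It is a regular function on
$Z^0$. If $w_i$ is a velocity of $v_i$ at $x_\nu(z)$, then 6.3 and 6.4 give
\[ \dot Q_j+\sum_{j'}\frac{\partial Q_j}{\partial y_{j'}}\,\omega_{j'}(w_i)
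   =O\big(e^{-\lambda/2}|a_j|\big). \]
The matrix $(a_j^{-1}\partial Q_j/\partial y_{j'})$ is close to the identity.
Solving the system with right hand side zero, we get a holomorphic function
$\xi_{i,\nu}:\mathbb D_\nu\to\bC^q$ such that
\begin{equation}\tag{8.2}
 \big(\omega_j(w_i)\big)_j=\xi_{i,\nu}(z)+O(e^{-\lambda/2}).
\end{equation}
On $\mathbb D_\nu\cap\mathbb D_{\nu'}$, the points $x_\nu(z)$ and $x_{\nu'}(z)$
differ by a tiny amount. All coefficients involved are at most $\exp(E^{O(1)})$;
for $\dot Q_j$ this follows from (a). Hence the same $w_i$ satisfies (8.2) for
both $\nu$ and $\nu'$.

We apply the same argument to the approximants at $o$. These do not depend on the
parameters, so the conormal forms of $V$ are $O(e^{-\lambda/2})$ on
$\varpi_*w_i$. Thus $w_i$ is within $e^{-\lambda/3}$ of its projection to the
inverse image of $V$.

\textit{Second step: a point near the origin.} Choose $z_1$ with
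$|z_1|=K^{-10p^2}$ and $d(z_1)\ge\sqrt{r_0}$; this is possible by (7.3). The
point $x_\nu(z_1)$ is at a tiny distance from $g(z_1)$, and
$|f(z_1)-x_0|\le C|z_1|$. By (c), the velocities at $x_\nu(z_1)$ satisfy
$\varpi_*w_i=v_i^X+O(K|z_1|)$. Hence their exterior product has norm at least
$K^{-C}$.

Since $\dim G=p-c$, we can renumber the vectors so that
$|\mathbf g\wedge\varpi_*w_1\wedge\cdots\wedge\varpi_*w_c|\ge K^{-C}$, for a unit
vector $\mathbf g$ of $\det G$. The $\sigma$ generate near $x_0\in U$, and
$|\mathbf t|\ge|z|^C$ along $f$ near $0$. So for a suitable $\sigma$, the vector
(5.2) has norm at least $K^{-C}$ at this point.

With this $\sigma$, let $\Psi_\nu(z)$ be the value of $\Psi$ at $x_\nu(z)$ on
$\xi_{1,\nu}(z),\ldots,\xi_{c,\nu}(z)$. It is holomorphic on $\mathbb D_\nu$. The
$s_\beta$ are constant along $f$, hence bounded at $x_\nu(z)$ by (7.2). From
(5.3) and (8.2) we obtain
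\begin{equation}\tag{8.3}
 |\Psi_\nu|\le\big(KR\max_i(1,\phi_i[h]^\#)\big)^{C_1},\qquad
 |\Psi_\nu-\Psi_{\nu'}|\le e^{-\lambda/4},\qquad|\Psi_\nu(z_1)|\ge K^{-C},
\end{equation}
where $C_1$ is an integer. Moreover $\Psi_\nu\wedge F$ is tiny for $|z|\le2$,
because $\Psi_\nu(z)$ lies on the line $\varpi x_\nu(z)$.

\textit{Third step: a smaller disc.} Let $\chi$ be a cut-off function, equal to
$0$ where $d\le2r_0$ and to $1$ where $d\ge3r_0$, with $|d\chi|\le C/r_0$. On
$\{|z|\le\rho^{(4)}\}$ put
\[ \Phi=\chi\,B^{C_1}\sum\chi_\nu\Psi_\nu . \]
By (8.3) and 7.5, $\bar\partial\Phi$ is the sum of two terms. One is uniformly
$O(e^{-\lambda/5})$. The other is supported in $\{d\le3r_0\}$ and has $L^1$ norm
at most $N^Cr_0e^{C\vartheta}$.

By (7.3) there is a circle $|z|=\rho$, with $\rho^{(6)}\le\rho\le\rho^{(5)}$, on
which $d\ge N^{-4}$. On this circle, (7.4) and (8.3) give
$|\Phi|\le(KRN)^C=e^{o(N)}$. Let $\hat h$ be the Cauchy integral of $\Phi$ over
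it. Then $\hat h$ is holomorphic, and $|\hat h|\le e^{o(N)}$ on
$\{|z|<\rho^{(7)}\}$. The Cauchy--Pompeiu formula gives
\[ |\hat h-\Phi|\le r_0^{1/3}\qquad
   \text{if }|z|\le2\text{ and }d(z)\ge\sqrt{r_0}. \]
In particular $|\hat h(z_1)|\ge e^{-o(N)}$. Applying the same estimate on a
suitable circle of radius between $1$ and $2$, and then the maximum principle, we
get $|\hat h\wedge F|\le e^{-E^2}$ on the unit disc.

Put $N'=\lfloor\delta N\rfloor$. We have $\rho_{N'}\le\rho^{(7)}$ and
$E\ge e^{\sqrt{N'}}$. Therefore $\hat h/|\hat h(z_1)|$ is a disc of size $N'$.
Since $\log R\le N'<N$, this contradicts the minimality of $N$.\qed

We can now conclude. Let $L$ be a leaf of $V_{|U}$. Every point of
$\mathrm{Ent}\cap L$ is of the form $f(0)$, with $f$ as in Section 2.

Suppose first that $\dim V_f<p$. On a dense Zariski open set $X_f'\subset X_f$
defined over $\Bbbk$, the intersection $V\cap T_{X_f}$ has constant rank less
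than $p$. So $L\cap X_f'$ is a manifold of dimension less than $p$. Its closure
in $L$ is an analytic set of dimension less than $p$, and it contains $f(0)$.
There are only countably many $\Bbbk$-varieties $X_f$.

Suppose next that $\dim V_f\ge p$. For each of the countably many triples
$(Z^0,X^0,\varpi)$, cover $L\cap X^0$ by countably many small plaques. By 8.1,
$f(0)$ belongs to one of the corresponding sets $\Sigma$. By 6.6 each of them has
dimension at most $2p-2$.

Thus $\mathrm{Ent}\cap L$ is contained in a countable union of sets of Hausdorff
dimension at most $2(p-1)$.\qed

\section*{References}
\small
\newcommand{\rf}[1]{\par\hangindent=2cm\makebox[2cm][l]{\textbf{[#1]}}}

\rf{AK00}Abramovich, D., Karu, K.: \textit{Weak semistable reduction in
characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.
\rf{BPR06}Basu, S., Pollack, R., Roy, M.-F.: \textit{Algorithms in real algebraic
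geometry}, 2nd ed., Springer (2006).
\rf{BM16}Bogomolov, F., McQuillan, M.: \textit{Rational curves on foliated
varieties}, in Foliation theory in algebraic geometry, Springer (2016), 21--51.
\rf{Bos01}Bost, J.-B.: \textit{Algebraic leaves of algebraic foliations over
number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.
\rf{BDPP13}Boucksom, S., Demailly, J.-P., P\u aun, M., Peternell, T.: \textit{The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative
Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.
\rf{CP19}Campana, F., P\u aun, M.: \textit{Foliations with positive slopes and
birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES
\textbf{129} (2019), 1--49.
\rf{Dem11}Demailly, J.-P.: \textit{Holomorphic Morse inequalities and the
Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011),
1165--1208.
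\rf{Dem21}Demailly, J.-P.: \textit{On the locus of higher order jets of entire
curves in complex projective varieties}, arXiv preprint (June 2021).
\rf{DR15}Diverio, S., Rousseau, E.: \textit{The exceptional set and the
Green--Griffiths locus do not always coincide}, Enseign. Math. \textbf{61}
(2015), 417--452.
\rf{Ein88}Ein, L.: \textit{Subvarieties of generic complete intersections},
Invent. Math. \textbf{94} (1988), 163--169.
\rf{GKP16}Greb, D., Kebekus, S., Peternell, T.: \textit{Movable curves and
semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.
\rf{GGr80}Green, M., Griffiths, P.: \textit{Two applications of algebraic
geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer
(1980), 41--74.
\rf{GHX26a}Guo, B., Hou, L., Xie, S.-Y.: \textit{Entire curves on surfaces of log
general type}, arXiv:2612.24584.
\rf{GHX26b}Guo, B., Hou, L., Xie, S.-Y.: \textit{A sharp second main theorem for
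entire curves on surfaces}, arXiv:2612.40979.
\rf{GHX26c}Guo, B., Hou, L., Xie, S.-Y.: \textit{Kobayashi hyperbolicity
conjecture}, arXiv:2612.13488.
\rf{Lan86}Lang, S.: \textit{Hyperbolic and Diophantine analysis}, Bull. Amer.
Math. Soc. \textbf{14} (1986), 159--205.
\rf{Mat95}Mattila, P.: \textit{Geometry of sets and measures in Euclidean
spaces}, Cambridge Univ. Press (1995).
\rf{McQ98}McQuillan, M.: \textit{Diophantine approximations and foliations},
Publ. Math. IH\'ES \textbf{87} (1998), 121--174.
\rf{Pom01}Pommaret, J.-F.: \textit{Partial differential control theory}, Kluwer
(2001).
\rf{QT26}Qin, X., Tian, Y.: \textit{Hyperbolicity of compact complex manifolds
under a two-plane curvature condition}, arXiv:2612.51168.
\rf{Voi96}Voisin, C.: \textit{On a conjecture of Clemens on rational curves on
hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213.
\rf{YC04}Yomdin, Y., Comte, G.: \textit{Tame geometry with application in smooth
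analysis}, Lecture Notes in Math. \textbf{1834}, Springer (2004).

\end{document}
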